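\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}{Claim}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem*{con}{Convention}

\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\begin{document}
\title{Linkages in Large Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k$, only finitely many $(2k+2)$-connected graphs fail to be $k$-linked. This proves Thomassen's conjecture for large graphs. The connectivity is best possible for all $k\geq 2$.
\end{abstract}

\section{Introduction}

A graph with at least $2k$ vertices is \emph{$k$-linked} if, however we pick distinct vertices $s_1,t_1,\ldots,s_k,t_k$, we can join $s_i$ to $t_i$ for all $i$ by pairwise disjoint paths. Larman and Mani~\cite{LM} and Jung~\cite{J} discovered that high connectivity forces this property. Bollob\'as and Thomason~\cite{BT} proved that connectivity $22k$ is enough, and Thomas and Wollan~\cite{TW} lowered this to $10k$.

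For $k=2$ the right value is six~\cite{J}, and Thomassen~\cite{T} proposed $2k+2$ in general. J{\o}rgensen refuted this with $K_{3k-1}$ minus $k$ independent edges, which has connectivity $3k-3$ (see~\cite{FKMPW}). That graph is small, so the conjecture survived for graphs with many vertices. The closest earlier result is due to Fr\"ohlich, Kawarabayashi, M\"uller, Pott and Wollan~\cite{FKMPW}. They proved that a $(2k+3)$-connected graph is $k$-linked if its order is large in terms of $k$ and its tree-width. We remove the dependence on tree-width and reach the conjectured connectivity.

\begin{thm}\label{thm:main}
For every $k$ there is an $N$ such that every $(2k+2)$-connected graph with at least $N$ vertices is $k$-linked.
\end{thm}

For each $k\geq2$ there are arbitrarily large $(2k+1)$-connected graphs that are not $k$-linked~\cite[Proposition~8.1]{FKMPW}, so the theorem is sharp.

The study of minors in large, highly connected graphs goes back to B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BMM,BKMM}. Kawarabayashi, Norin, Thomas and Wollan~\cite{KNTW1,KNTW2} determined the large $6$-connected graphs without a $K_6$ minor, and Erginsoy~\cite{E} recently did the same for $K_7$ and connectivity seven. Norin and Thomas announced the corresponding theorem for all $K_t$. According to~\cite{FKMPW}, they also indicated that their methods make large $(2k+3)$-connected graphs $k$-linked. To our knowledge no proof of that statement has appeared. Theorem~\ref{thm:main} contains it.

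Several ideas below come from~\cite{FKMPW}: the token game on an auxiliary graph, the use of Wilson's theorem, the compression of a linkage inside a block, and a degree count organised along the block tree. We prove the versions that we need from scratch.

\section{Outline}

The cases $k\leq2$ are known, so we use the following convention.

\begin{con}
Let $k\geq3$, let $G$ be a $(2k+2)$-connected graph, and let $T=\{s_1,t_1,\ldots,s_k,t_k\}$ be a set of $2k$ \emph{terminals} for which the desired paths do not exist. The terminals $s_i$ and $t_i$ are \emph{partners} and form a \emph{pair}.
\end{con}

Our aim is to bound $|G|$. Graphs are finite and simple, and $N(U)$ is the set of vertices outside $U$ with a neighbour in $U$.

Section~\ref{sec:strips} introduces \emph{bands}. These are long path-like parts of $G$ in which every bag allows the same reroutings. An auxiliary graph $\Gamma$ records which of the paths through the band can be made adjacent. In Section~\ref{sec:tokens} we use a token game to show that $\Gamma$ contains no large star and no large block with a triangle.

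Sections~\ref{sec:relink} and~\ref{sec:rural} play these restrictions against the connectivity of $G$. One case is borderline: $\Gamma$ may consist essentially of one block, with the band cut off by exactly $2k+2$ vertices. We exclude it by a switching argument. In the other cases a degree count shows that a long band must be attached to the rest of $G$ along one side. Moreover, the vertices on that side send on average at most two edges into the band. The first statement settles bounded tree-width.

For large tree-width, Section~\ref{sec:main} applies the excluded minor structure theorem. Each vortex splits into boundedly many bands and bags. The second statement then lets us apply Euler's formula as if there were no vortices. This produces a large planar region whose vertices are all adjacent to the same $2k-4$ apex vertices, and that region yields the linkage.

\section{Regular Strips}\label{sec:strips}

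A \emph{strip} of \emph{length} $\ell$ and \emph{adhesion} $q$ consists of subgraphs $H_1,\ldots,H_\ell$ of $G$, its \emph{bags}, and $q$-sets $S_0,\ldots,S_\ell$, its \emph{adhesion sets}, such that
\begin{enumerate}[(S1)]
\item for $0<i<\ell$, the vertices common to $H_1\cup\dots\cup H_i$ and $H_{i+1}\cup\dots\cup H_\ell$ are exactly those of $S_i$;
\item each $H_i$ contains $q$ disjoint $S_{i-1}$--$S_i$ paths.
\end{enumerate}
A \emph{linkage} of the strip is a set of $q$ disjoint $S_0$--$S_\ell$ paths in it. Each of these meets every $S_i$ exactly once. Fix a \emph{foundational} linkage $P_1,\ldots,P_q$, and call the vertex of $P_\alpha$ in $S_i$ the \emph{$\alpha$-vertex} of $S_i$.

Any interval of consecutive bags is again a strip. In a linkage $\RR$ of an interval, $R_\alpha$ is the path that starts in the $\alpha$-vertex. The \emph{permutation} of $\RR$ maps $\alpha$ to the label of the last vertex of $R_\alpha$. The \emph{type} of the interval consists of three sets:
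\begin{itemize}
\item the labels of its non-trivial foundational paths;
\item the permutations of its linkages;
\item the pairs $\alpha\beta$ for which it contains a \emph{witness}, that is, a linkage $\RR$ and an $R_\alpha$--$R_\beta$ path with no inner vertex on $\RR$.
\end{itemize}
Linkages extend along the foundational paths, so enlarging an interval can only enlarge these sets. A strip is \emph{regular} if each bag has the type of the whole strip. The next lemma is an easy relative of Simon's factorisation theorem~\cite{Si}.

\begin{lem}\label{lem:factor}
For all $q$ and $\ell$ there is an $M$ with the following property. The bags of any strip of adhesion $q$ can be partitioned into at most $M$ intervals, each of which is a single bag or becomes a regular strip of length $\ell$ when suitable consecutive bags are merged.
\end{lem}

\begin{proof}
We use induction on the type; chains of types have length bounded in terms of $q$. Starting from the left, repeatedly split off a shortest interval of the full type. If this succeeds $\ell$ times, add the remaining bags to the $\ell$th interval. Otherwise we have fewer than $\ell$ intervals and a remainder of smaller type. Each of these intervals consists of a possibly empty interval of smaller type followed by one bag.
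\end{proof}

Take a regular strip of length $\ell\geq2$, and let $\theta$ be the set of vertices on its trivial foundational paths. Delete $\theta$ from the union of the bags, and let $H$ be a component that contains a foundational path. Let $A$ be the set of vertices of $\theta$ that are joined to $H$ in the strip. We call $(H,A)$ a \emph{band} and the elements of $A$ its \emph{apices}. Bags, adhesion sets and linkages are from now on restricted to $H$.

Let $\lambda$ be the set of labels of the paths in $H$, and put $n=|\lambda|$. Identify each apex with its label. The \emph{auxiliary graph} $\Gamma$ has vertex set $\lambda\cup A$, and its edges are the witnessed pairs with at least one end in $\lambda$. It has the following properties.
\begin{enumerate}[(B1)]
\item The adhesion sets are pairwise disjoint, every bag is connected, $\Gamma[\lambda]$ is connected, and every apex has a neighbour in $\lambda$.
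\item The permutation of every linkage is an automorphism of $\Gamma$ that fixes each apex.
\item In any two consecutive bags, every edge of $\Gamma$ has a witness whose permutation is the identity.
\end{enumerate}
Property (B1) holds because $H$ is connected and every bag has the full type. The permutations in the type form a group, since we may use any two of them in consecutive bags. Using $\pi$ in one bag and a witness for $\pi(\alpha)\pi(\beta)$ in the next gives a witness for $\alpha\beta$, which proves (B2). For (B3), follow a witness in one bag by the inverse permutation in the next. Any two or more consecutive bags form a \emph{sub-band} with the same graph $\Gamma$.

The \emph{interior} of the band is $H-S_0-S_\ell$. We call the band
\begin{itemize}
\item \emph{closed} if $G$ has a vertex outside $H\cup A$ and every edge of $G$ at an interior vertex belongs to the strip;
\item \emph{wide} if $n\geq 2k+2$;
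\item \emph{open} if it is wide and satisfies the conditions for being closed except at the vertices of one foundational path $P_\omega$, its \emph{side}. Here we require that $\omega$ has degree one in $\Gamma[\lambda]$ and that $V(P_\omega)\subseteq V(R_\omega)$ for every linkage $\RR$.
\end{itemize}
In a closed or open band, the connectivity of $G$ gives the following.
\begin{equation}\label{eq:conn}
\parbox{0.85\textwidth}{Every non-empty set of interior vertices that avoids the side has at least $2k+2$ neighbours, all of them in $H\cup A$.}
\end{equation}

A band is \emph{long} if $\ell$ exceeds a suitable function of $k$ and $q$. Constants hidden in $O(1)$, and positive constants written as $\eps$, depend only on $k$ and $q$.

We end this section with two lemmas that route the terminals.

\begin{lem}\label{lem:many}
Let $A\subseteq V(G)$ with $|A|\geq 2k-1$. Let $B_1,\ldots,B_m$ be disjoint connected sets in $G-A$ with $A\subseteq N(B_i)$ and $|N(B_i)\sm A|\leq3$. Then $m$ is bounded in terms of $k$.
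\end{lem}

\begin{proof}
Let $m$ be large, and discard the sets that contain a terminal. If some terminal outside $A$ is adjacent to many of the sets, add it to $A$ and keep only those sets. So we may assume that $|A|\geq2k$ or that no $B_i$ has a neighbour in $T\sm A$.

If $|A|\geq 2k$, take $2k$ disjoint $T$--$A$ paths. Otherwise delete two vertices of $N(B_1)\sm A$ and take $2k$ disjoint paths from $T$ to $A\cup\{b\}$ for some $b\in B_1$. Then the path ending in $b$ is the only one that meets $B_1$.

Call a set $B_i$ \emph{private} if exactly one path meets it. A path passing through $B_i$ uses two vertices of $N(B_i)\sm A$. Hence a set that is met but is not private contains the penultimate vertex of a path, and there are at most $2k$ such sets. Cut each path at the first private set that it meets, if any. If the path ended in $A$, continue it inside that set to its old end.

Now at most $4k$ sets are met. A path that does not end in $A$ can be extended through its private set to the end of its partner's path. The other pairs can be joined through unused sets. This is a contradiction.
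\end{proof}

Let $H'$ be a sub-band that contains no terminal, with first and last adhesion sets $S$ and $S'$. A \emph{routing} to $H'$ is a set of $2k$ disjoint paths from $T$ to $S\cup S'\cup A$ that meet $H'\cup A$ only in their last vertices.

\begin{lem}\label{lem:routing}
Let $(H,A)$ be a long band.
\begin{enumerate}[(i)]
\item If it is closed, then $2n+|A|\geq2k+2$. Every long sub-band without terminals has a routing that avoids any two prescribed non-terminals in $S\cup S'\cup A$.
\item If it is wide, then some long sub-band has a routing. This routing can be chosen to avoid one prescribed vertex of $A\sm T$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the set $S\cup S'\cup A$ separates $G$, and Menger's theorem applies after two vertices are deleted.

For (ii), delete the prescribed vertex, if any; we use only $2k$-connectivity. Take many disjoint long sub-bands $M_i$ without terminals, and let $I_i$ be the interior of $M_i$. Suppose that none of them has a routing. Then for each $i$ there is a set $X_i$ of fewer than $2k$ vertices that separates $T$ from $M_i-I_i$ in $G-I_i$. Let $U_i$ be the set of vertices reachable from $T\sm X_i$ in $G-I_i-X_i$.

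Each $X_i$ meets fewer than $2k$ sub-bands. So we can choose $2k+1$ indices, say $1,\ldots,2k+1$, such that $X_i\cap M_j=\emptyset$ whenever $i\neq j$. Since $M_j$ is connected and some foundational path avoids $X_i$, the set $U_i$ misses $M_j$ as well.

Let $I=I_1\cup\dots\cup I_{2k+1}$. For sets $U$ disjoint from $I$ put
\[f(U)=|(U\cup N(U)\cup T)\sm I|-|U|.\]
This function is non-negative and submodular, and $f(U_i)\leq2k-1$. Let $V_j=U_1\cup\dots\cup U_j$. The set $V_j\cap U_{j+1}$ has no neighbour in $I$, so $f(V_j\cap U_{j+1})\geq2k$ by connectivity. Hence $f(V_{j+1})\leq f(V_j)-1$, and $f(V_{2k+1})<0$. This is a contradiction.
\end{proof}

\section{Token Movements}\label{sec:tokens}

A routing places one token on $\Gamma$ for each terminal. If the terminal's path ends in the $\alpha$-vertex of $S$ or of $S'$, it gives a \emph{left} or a \emph{right} token on $\alpha$, respectively. If it ends in an apex, the token lies on that apex. We write $n_L$ and $n_R$ for the numbers of left and right tokens. A vertex of $\lambda$ without a left token is a \emph{left hole}. The \emph{left moves} are as follows.
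\begin{enumerate}[(M1)]
\item Slide a left token to an adjacent left hole or an adjacent empty apex.
\item Move a token from an apex to an adjacent left hole, where it becomes a left token, and delete the apex.
\item \emph{Cancel} two partners on adjacent vertices, provided one is a left token and the other is a left token or lies on an apex. In the latter case delete that apex.
\end{enumerate}
Right moves are defined symmetrically. The game is \emph{won} when each remaining pair consists of a left and a right token on the same vertex.

\begin{lem}\label{lem:game}
The position given by a routing to a long sub-band cannot be won.
\end{lem}

\begin{proof}
A shortest winning sequence has length $O(1)$. For each left move use the next two bags from the left, with the witness that (B3) provides for the edge concerned. Extend the paths of the tokens involved along the witnessing path, and extend the paths of all other left tokens along the linkage. Treat right moves in the same way from the right. Finally join the remaining pairs along foundational paths. This gives the desired paths in $G$.
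\end{proof}

Since $\Gamma[\lambda]$ is connected, the left tokens can be slid so as to occupy any subset of $\lambda$ of size $n_L$, if we do not care which token goes where. If $n_L<n$, we can \emph{fill} any set $A'$ of apices without increasing $n_L$ or $n_R$. This means that afterwards every vertex of $A'$ carries a token or every token lies on $A'$. Tokens that remain on other apices are \emph{waiting}.

For $C\subseteq\lambda$ let $\Lambda(C)$ and $A(C)$ be the sets of neighbours of $C$ in $\lambda\sm C$ and in $A$, respectively. Put
\[\mu(C)=2|\Lambda(C)|+|A(C)|.\]
Degrees of labels always refer to $\Gamma[\lambda]$. The next two lemmas are variants of Lemmas~4.10 and~4.11 of~\cite{FKMPW}.

\begin{lem}\label{lem:star}
Let $C\subseteq\lambda$ be connected. A position with $j$ pairs can be won if $n_L,n_R\leq n-|C|$ and $\mu(C)\geq2j+1$.
\end{lem}

\begin{proof}
Cancelling a pair preserves the hypotheses, so by induction it suffices to cancel a pair or to win. Fill $A(C)$. Turn waiting tokens into left tokens as long as $n_L<|\Lambda(C)|$. On each side, clear $C$ and occupy as much of $\Lambda(C)$ as possible.

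Consider the tokens on $A(C)$ together with the left tokens on $\Lambda(C)$. If two of them are partners, cancel them through $C$. So assume that none are, and likewise on the right. In particular $A(C)$ is full. If $\Lambda(C)$ is full on one side, then $j\geq|\Lambda(C)|+|A(C)|\geq\mu(C)/2$, which is false. So no token is waiting, and all left and right tokens lie on $\Lambda(C)$. Hence each pair has one left and one right token, and $j<|\Lambda(C)|$. Using $C$ and a spare vertex of $\Lambda(C)$, we can rearrange the left tokens arbitrarily.
\end{proof}

\begin{thm}[Wilson~\cite{W}]\label{thm:wilson}
In a $2$-connected graph that contains a triangle, any placement of labelled tokens that leaves a vertex empty can be slid into any other placement of the same tokens.
\end{thm}

The same conclusion holds trivially for a single edge.

\begin{lem}\label{lem:block}
Let $D\subseteq\lambda$ induce an edge or a $2$-connected graph with a triangle. A position with $j$ pairs and $n_L,n_R<n$ can be won if
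\begin{enumerate}[(i)]
\item $2|D|+|\Lambda(D)|+|A(D)|\geq2j+3$, or
\item $D=\lambda$, $2n+|A|=2j+2$, and any two apices have a common neighbour.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Again it suffices to cancel a pair or to win, and we may assume $j\geq 2$. Let $d=|D|$. Fill $A(D)$, and turn waiting tokens into left tokens as long as $n_L<|\Lambda(D)|+d-1$. On each side occupy first $\Lambda(D)$ and then at most $d-1$ vertices of $D$, placing any further tokens elsewhere.

Suppose that a left token on $D$ has its partner on $A(D)$ or among the left tokens on $D\cup\Lambda(D)$. Then Theorem~\ref{thm:wilson} lets us cancel the pair. Assume that this does not happen. If $D$ carried $d-1$ left tokens, there would be at least $2(d-1)+|\Lambda(D)|+|A(D)|>2j$ tokens. So $D$ has two left holes, no token is waiting, and all left tokens lie on $D\cup\Lambda(D)$. The same holds on the right.

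Now any token can enter $D$ and leave a hole there. So every pair can be cancelled unless it has one left and one right token, and we may assume that all pairs are of this kind. If $d=2$, then $|\Lambda(D)|\geq2j-1>j$, and Lemma~\ref{lem:star} applies. If $d\geq3$, slide the tokens on both sides onto a common subset of $D\cup\Lambda(D)$ that contains some $u\in D$ and misses two vertices of $D$. By Theorem~\ref{thm:wilson}, the left token on $u$ can be exchanged with any other left token; a token on $\Lambda(D)$ is first moved into $D$ for this purpose. These transpositions generate all permutations.

(ii) After filling $A$ we have $n_L=n_R=n-1$. A pair on two apices can be cancelled by moving the left hole to a common neighbour, and then (ii) still holds. Any other pair that does not consist of a left and a right token can be cancelled by Theorem~\ref{thm:wilson}, and then (i) holds. If no such pair is left, Theorem~\ref{thm:wilson} wins the game.
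\end{proof}

A \emph{piece} is a block of $\Gamma[\lambda]$ that contains a triangle, or an edge that lies in no such block. The pieces partition the edges of $\Gamma[\lambda]$, and no label outside a piece has two neighbours in it.

\begin{cor}\label{cor:gamma}
Every long band that is closed or wide has $n\geq2$ and satisfies the following.
\begin{enumerate}[(i)]
\item $\mu(\alpha)\leq2k$ for all $\alpha\in\lambda$.
\item $2|D|+|\Lambda(D)|+|A(D)|\leq2k+2$ for every piece $D$.
\item If $\alpha\beta$ is an edge of $\Gamma[\lambda]$ in no triangle and $\deg\beta\geq3$, then $\mu(\alpha)<2k$.
\item If the band is closed and $\Gamma[\lambda]$ is a piece, then $2n+|A|=2k+2$ and some two apices have no common neighbour.
\end{enumerate}
\end{cor}

\begin{proof}
Lemma~\ref{lem:routing} gives a routing with $n_L,n_R<n$. If $n=1$, all tokens lie on apices and can be cancelled. Statements (i), (ii) and (iv) follow from Lemmas~\ref{lem:game}, \ref{lem:star} and~\ref{lem:block}.

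Suppose that (iii) fails. Then $\mu(\{\alpha,\beta\})\geq2k+2$. Since $n\geq\deg\alpha+\deg\beta$, we also have $2n+|A|\geq2k+4$. By Lemma~\ref{lem:star} it suffices to reach a position with $n_L,n_R\leq n-2$. This is automatic in a wide band.

In a closed band, the sets of ends of the routings to a fixed sub-band are the bases of a matroid. Some basis has $n_L\leq n-2$, and some basis has $n_R\leq n-2$. Pass from the former to the latter by single exchanges, and stop as soon as $n_R\leq n-2$. If then $n_L>n-2$, we have $n_R=n-2$. The number of empty apices is therefore $|A|-2k+n_L+n_R\geq n_L-(n-2)$, and we can slide the excess left tokens onto them.
\end{proof}

\begin{lem}\label{lem:universal}
Let a long band be closed or wide, with exactly $2k-4$ apices, each adjacent to all of $\lambda$. Then $A\subseteq T$, and $T\sm A$ consists of two pairs.
\end{lem}

\begin{proof}
Take a routing, which avoids a vertex of $A\sm T$ if there is one. If it puts $j$ tokens on $\lambda$, then $j-4$ apices are empty. Cancel all pairs with exactly one token on an apex. Of the pairs with both tokens on $\lambda$, we can cancel $j-4$ through empty apices and deal with one more inside $\Gamma[\lambda]$. The pairs on apices can then be cancelled too. By Lemma~\ref{lem:game} there are thus at least $j-2$ pairs on $\lambda$. Hence $j=4$, these four tokens form two pairs, and no apex was avoided.
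\end{proof}

\section{Relinkages}\label{sec:relink}

Let $K$ be a graph with disjoint vertex sets $S,S'$ of equal size, and let $\RR$ be a linkage from $S$ to $S'$. A \emph{bubble} is a component of $K-\RR$. Its neighbours are its \emph{attachments}.

For $v\notin S'$ let $v^+$ be the successor of $v$ on $\RR$, with $v^+=v$ if $v$ is not on $\RR$. We use a form of the residual digraph of $\RR$. It has vertex set $V(K)$ and an arc $x\to y^+$ whenever $y\notin S'$ is equal or adjacent to $x$; loops are ignored. The arcs $x\to x^+$ are \emph{straight}. We write $x\preceq y$ if there is a directed path from $x$ to $y$.

To \emph{switch} along a directed cycle, make $y$ the predecessor of $x$ for each arc $x\to y^+$ of the cycle. The successor map remains a bijection from $V(K)\sm S'$ to $V(K)\sm S$, and following it from $S$ gives a new linkage. Vertices off the cycle keep their predecessors. If the cycle uses the straight arc $x\to x^+$, then $x$ is \emph{freed}: it is not on the new linkage.

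Number the strong components of the digraph so that no arc goes backwards, and let $t(v)$ be the number of the component of $v$. Put $t(v)=-\infty$ for $v\in S$, and $t(v^+)=\infty$ for $v\in S'$. The \emph{lifetime} of $v$ is the interval $I(v)=[t(v),t(v^+)]$.

\begin{lem}\label{lem:life}
\begin{enumerate}[(i)]
\item The lifetimes on each path of $\RR$ follow one another and cover the real line. Vertices off $\RR$ have one-point lifetimes. Adjacent vertices have intersecting lifetimes.
\item For any interval $I$, each path has at most two vertices whose lifetimes meet $I$ without being contained in it.
\item A vertex with a one-point lifetime is avoided by some linkage.
\item Suppose that no lifetime is a point, and that lifetimes on $R_\alpha$ and on another path share a finite endpoint. Then some linkage joins the first vertex of $R_\alpha$ to the last vertex of another path.
\end{enumerate}
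\end{lem}

\begin{proof}
If $x$ and $y$ are adjacent, then $t(x)\leq t(y^+)$ and $t(y)\leq t(x^+)$. This gives (i), and (ii) follows. If $v$ is on $\RR$ and $t(v)=t(v^+)$, switch along a cycle through $v\to v^+$. In (iv), some directed cycle meets $R_\alpha$. It meets each path at most once, so switching along it permutes the ends of these paths cyclically.
\end{proof}

\begin{lem}\label{lem:thin}
Let $(H,A)$ be a closed or open band. Let $K$ be an induced subgraph of $H$ with a linkage of $d$ paths from $K\cap S_0$ to $K\cap S_\ell$, where both sets have size $d$. Suppose that $K$ is adjacent to at most $2k+1-2d$ apices. Suppose also that every vertex of $K$ on the side, or with a neighbour in $H-K$, lies on every linkage of $K$. Then no lifetime in $K$ is a point. In particular, the linkage spans $K$ and its paths are induced.
\end{lem}

\begin{proof}
Otherwise let $U$ be the non-empty set of vertices whose lifetime is a given point. By Lemma~\ref{lem:life}(iii), $U$ avoids the side and has no neighbour in $H-K$. By Lemma~\ref{lem:life}(ii), it has at most $2d$ neighbours in $K$. This contradicts~\eqref{eq:conn}. A chord $xy$ with $x$ before $y$ would give $t(y)\leq t(x^+)$, so there is none.
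\end{proof}

The rest of this section prepares the borderline case, Corollary~\ref{cor:gamma}(iv).

\begin{con}
Let $(H,A)$ be a closed band with $2n+|A|=2k+2$, and let $a,b$ be apices without a common neighbour in $\Gamma$. The labels adjacent to $b$ form the \emph{second class}, and the other labels in $\lambda$ form the \emph{first class}.
\end{con}

Both classes are non-empty. By (B2), every path of every linkage starts and ends in the same class, which we call the class of the path. A first class path, or a bubble attached to one, is not adjacent to $b$. The same holds for the second class and $a$. A bubble is \emph{two-sided} if it has attachments in both classes.

\begin{lem}\label{lem:bubble}
Some linkage $\RR$ of $H$ has a two-sided bubble $B$ such that, in the digraph of $H-B$, no attachment $x$ of $B$ satisfies $x^+\preceq x$.
\end{lem}

\begin{proof}
Suppose first that no linkage has a two-sided bubble. Fix a linkage $\RR$, and give each vertex the class of its path or of the attachments of its bubble. We claim that no directed cycle meets both classes. Otherwise take such a cycle with fewest non-straight arcs. It has an arc $x\to y^+$ with $x\in R_\beta$ and $y\in R_\alpha$ in different classes.

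If the cycle had no vertex after $x$ on $R_\beta$, and no vertex up to $y$ on $R_\alpha$, switching would give a path that changes class. So it has such a vertex $u$. Replace the section of the cycle from $x$ to $u$, or from $u$ to $y^+$ respectively, by straight arcs. The resulting closed walk has fewer non-straight arcs and contains a cycle through $x\to x^+$ or $y\to y^+$. By minimality, this cycle stays in one class. Switching along it frees one of $x,y$ and does not affect the other class. The freed vertex then lies in a two-sided bubble, which proves the claim.

Now choose an interior vertex with an inclusionwise minimal lifetime, and let $U$ be the set of all vertices with this lifetime. They lie in one strong component and hence in one class. So $U$ is not adjacent to both $a$ and $b$. By Lemma~\ref{lem:life}, it has at most $2n$ neighbours in $H$. This contradicts~\eqref{eq:conn}.

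We may therefore choose $\RR$ and a two-sided bubble $B$ with $|B|$ maximum. Suppose that a directed cycle in the digraph of $H-B$ uses the straight arc leaving some attachment. Take such a cycle with fewest non-straight arcs. After switching, $B$ lies in a larger bubble $B'$.

Let $y\in R_\beta$ be any attachment of $B$. We show that $B'$ has an attachment in the class of $\beta$. If the cycle has no vertex up to $y$ on $R_\beta$, or none after $y$, then $y$ lies on a new path that starts or ends like $R_\beta$. Otherwise let $u$ and $u'$ be the first and last vertices of $R_\beta$ on the cycle. By minimality, the section of the cycle from $u$ to $u'$ is straight. So all vertices from $u$ to $y$ are freed, and $B'$ attaches to the predecessor of $u$, which lies on the new path that starts like $R_\beta$. Hence $B'$ is two-sided, a contradiction.
\end{proof}

Fix $\RR$ and $B$ as in Lemma~\ref{lem:bubble}.

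\begin{lem}\label{lem:span}
Let $W\subseteq B$ be connected, with three neighbours on one path of $\RR$. Then for some path $R_\beta$ of the other class there are two disjoint $W$--$R_\beta$ paths in $H[B\cup R_\beta]$.
\end{lem}

\begin{proof}
The argument is symmetric in the classes, so let the three neighbours lie in the first class. The relation $\preceq$ refers to $H-B$, and attachments are those of $B$.

Suppose that $x,y$ are attachments with $x^+\preceq y$. By Lemma~\ref{lem:bubble}, a directed path from $x^+$ to $y$ contains no vertex up to $x$ on the path of $x$, and no vertex after $y$ on the path of $y$. Close it to a cycle through $B$ and switch. One of the new paths follows $\RR$ up to $x$, crosses $B$, and follows $\RR$ from $y$. Thus:
\begin{equation}\label{eq:same}
\text{attachments $x,y$ with $x^+\preceq y$ lie in the same class.}
\end{equation}
Now let $x,y$ be first class attachments with $x^+\preceq y$. Let $u$ and $u'$ be attachments on a second class path $R_\beta$, with $u$ before $u'$. By~\eqref{eq:same}, a directed path from $x^+$ to $y$ avoids $R_\beta$. Therefore:
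\begin{equation}\label{eq:twist}
\text{there are no disjoint $x$--$u'$ and $u$--$y$ paths through $B$.}
\end{equation}
Indeed, such paths would combine with that directed path and the straight arcs from $u^+$ to $u'$ to form a directed cycle. Switching along it would give a path that changes class.

Call a subset of $B$ \emph{meagre} if no second class path $R_\beta$ is joined to it by two disjoint paths in $H[B\cup R_\beta]$. Suppose that $W$ is meagre, and enlarge it to a maximal connected meagre set. For each second class path $R_\beta$ that has an attachment, choose a vertex $c_\beta$ that meets all $W$--$R_\beta$ paths in $H[B\cup R_\beta]$. If $R_\beta$ has only one attachment, let that be $c_\beta$. Let $C$ be the set of these vertices, and define
\[Y=\{y\in H-B:\ x^+\preceq y\text{ and }y^+\preceq x'\text{ for some first class }x,x'\in N(W)\sm B\}.\]
The middle one of our three neighbours lies in $Y$, and $Y$ consists of interior vertices. We count the neighbours of $U=(W\sm C)\cup Y$.

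\emph{Neighbours in $B$ lie in $C$.} If $z\in B$ has a neighbour in $W\sm C$, then $W\cup\{z\}$ is meagre, so $z\in W$. Next let $z\in B\sm W$ be adjacent to some $y\in Y$. Then $y$ is an attachment, of the first class by~\eqref{eq:same}. There are no two disjoint paths to any second class $R_\beta$ of which one starts in $z$ and avoids $W$ and the other starts in $W$. Depending on the order of their ends, they would contradict~\eqref{eq:twist} either for $x^+\preceq y$ or for $y^+\preceq x'$.

By Menger's theorem, with $W$ contracted, one of two things holds for each $\beta$. Either a single vertex separates $W\cup\{z\}$ from $R_\beta$, or $W$ separates $z$ from $R_\beta$. In both cases, adding a $z$--$W$ path in $B$ to $W$ does not create two disjoint paths to $R_\beta$. This contradicts the maximality of $W$.

\emph{Neighbours outside $B$.} Let $v\notin B$ be a neighbour of $Y$, or a first class neighbour of $W$. Then there are first class $x,x'\in N(W)\sm B$ with $v\preceq x'$ and, unless $v\in S_\ell$, with $x^+\preceq v^+$. So $v\in Y$ if $v$ is not on $\RR$. Of three such vertices on one path, the middle one lies in $Y$. Hence each path contains at most two of them outside $Y$.

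Suppose that such a $v$ lies on a second class path $R_\beta$ with an attachment $u$. If $u$ comes after $v$, then $x^+\preceq u$. If $u$ comes before $v$, then $u^+\preceq x'$. Both contradict~\eqref{eq:same}. So $v$ is the only attachment on $R_\beta$, and $v=c_\beta$. Every neighbour of $W\sm C$ on $R_\beta$ also equals $c_\beta$.

Thus each second class path with an attachment accounts for at most one neighbour of $U$, namely $c_\beta$, and every other path accounts for at most two. As $B$ is two-sided, $|N(U)|\leq2n-1+|A|=2k+1$. This contradicts~\eqref{eq:conn}.
\end{proof}

\section{Rural Societies}\label{sec:rural}

A \emph{society} $(J,\Omega)$ is a graph $J$ with a cyclically ordered set $\Omega$ of vertices. It is \emph{rural} if $J$ can be drawn in a disc with $\Omega$ on the boundary in this order. A \emph{cross} consists of two disjoint paths whose ends alternate in $\Omega$ and whose inner vertices avoid $\Omega$. We use the two paths theorem in the following form.

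\begin{thm}[\cite{RS9,Se,T}]\label{thm:cross}
If $(J,\Omega)$ has no cross, then there are pairwise disjoint, pairwise non-adjacent, non-empty sets $U_i\subseteq V(J)\sm\Omega$ with $|N(U_i)|\leq3$ such that the society becomes rural when each $U_i$ is replaced by one vertex with the same neighbours.
\end{thm}

We call the sets $U_i$ \emph{hidden}. The next two lemmas dispose of the two special shapes of $\Gamma$.

\begin{lem}\label{lem:narrow}
In a long closed band, $\Gamma[\lambda]$ is not a piece.
\end{lem}

\begin{proof}
Otherwise, by Corollary~\ref{cor:gamma}(iv), we may take $\RR$ and $B$ as in Lemma~\ref{lem:bubble}. For $W\subseteq B$ put
\[\delta(W)=|N(W)\cap B|+\sum_{\gamma\in\lambda}\min\{2,|N(W)\cap R_\gamma|\}.\]
Since $B$ is adjacent to neither $a$ nor $b$, every non-empty subset of $B$ has at least $2n+2$ neighbours in $H$. By Lemma~\ref{lem:span}, a single vertex of $B$ has at most two neighbours on each path. So $\delta(\{v\})\geq2n+2$ for all $v\in B$, whereas $\delta(B)\leq2n$.

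Let $W$ be a minimal non-empty connected set with $\delta(W)\leq2n$. It has three neighbours on some path $P$ of $\RR$. If $W$ has two neighbours on a path of the other class, call that path $Q$. If not, take the two paths from $W$ to $R_\beta$ given by Lemma~\ref{lem:span}. Let $u,u'$ be their second vertices, where $u$ leads to the earlier end on $R_\beta$, and let $Q$ be the formal one-edge path $uu'$.

Let $J$ consist of $W$, $P$, $Q$ and the edges from $W$ to $W\cup P\cup Q$. Let $\Omega$ consist of the first and last vertex of $P$, followed by the last and first vertex of $Q$. A cross would give a linkage that exchanges the classes of two paths. So there is none.

For $W'\subseteq W$ put
\[\delta'(W')=|N(W')\cap W|+\min\{2,|N(W')\cap P|\}+\min\{2,|N(W')\cap Q|\}.\]
Then $\delta'(W)=4$. The other contributions to $\delta(W')$ total at most $\delta(W)-4\leq2n-4$. Hence $\delta'(\{v\})\geq6$ for all $v\in W$, and $\delta'(W')\geq4$ for all non-empty connected $W'\subseteq W$.

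A hidden set $U$ that meets $P$ has two neighbours on $P$, and similarly for $Q$. So a component $W'$ of $U\cap W$ would have $\delta'(W')\leq|N_J(U)|\leq3$. Thus every hidden set lies inside $P$ or inside $Q$.

In the drawing given by Theorem~\ref{thm:cross}, contract $P$ and $Q$ to two vertices and join them along the boundary. Let $p$ and $p'$ be the numbers of their neighbours in $W$. Euler's formula gives $|E(H[W])|+p+p'\leq3|W|-1$. Therefore
\[6|W|\leq\sum_{v\in W}\delta'(\{v\})\leq2\bigl(|E(H[W])|+p+p'\bigr)\leq6|W|-2,\]
a contradiction.
\end{proof}

\begin{lem}\label{lem:cycle}
There is no long closed band in which $\Gamma[\lambda]$ is a cycle of length at least four and there are exactly $2k-4$ apices, each adjacent to all of $\lambda$.
\end{lem}

\begin{proof}
Suppose there is one. By Lemma~\ref{lem:universal}, $A\subseteq T$ and $T\sm A$ consists of two pairs. The graph $G'=G-A$ is $6$-connected. We may assume that $H$ contains no terminal. Let $H'=H_3\cup\dots\cup H_{\ell-2}$. Each vertex of $T\sm A$ lies in the component of $G'-H'$ that contains $H_1$ or in the one that contains $H_\ell$.

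Suppose that both of these components, which may coincide, contain terminals. Then both ends of $H'$ can be reached from $T\sm A$. By matroid exchange, some routing to $H'$ has both left and right tokens. Cancel the pairs on $A$. If one side has three tokens, two of them are partners and can be cancelled along the arc that avoids the third. If each side has two tokens, they can be moved to any positions on the cycle. So this position can be won, contrary to Lemma~\ref{lem:game}.

We may thus assume that the component containing $H_\ell$ has no terminal. Let $S$ be the middle adhesion set, ordered cyclically as in $\Gamma$. Let $J$ be the union of that component and all bags to the right of $S$. Since $S$ separates $G'$, we have $n\geq6$. A routing has four left tokens and avoids $J$.

If $(J,S)$ has no cross, then it is rural, as $G'$ has no separator of size three. All vertices of $J-S$ have degree at least six. Such a plane graph has at most $(n+3)^2/12$ vertices~\cite[Corollary~3]{ABH}, which is impossible for a long band. So $(J,S)$ has a cross.

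Play the game to the left of $S$, and first cancel the pairs on $A$. If the other two pairs do not alternate on the cycle, cancel them as well. If they do, slide their tokens to the four ends of the cross and complete their paths along it. Either way we obtain the desired paths.
\end{proof}

\begin{con}
Until Theorem~\ref{thm:band}, let $(H,A)$ be a long band, closed or open, in which $\Gamma[\lambda]$ is not a piece.
\end{con}

\begin{lem}\label{lem:reference}
The foundational linkage $\PP$ can be chosen, without changing any labels, so that its paths are induced in $H$ and every bubble attaches to at least two of them.
\end{lem}

\begin{proof}
Call a bubble \emph{local} if it attaches to only one path. Choose $\PP$ so that the non-local bubbles have as many vertices as possible. Let $K$ be induced by some $P_\alpha$ and its local bubbles. Suppose that $P_\alpha$ could be rerouted in $K$ so as to avoid a vertex with a neighbour in $H-K$. Then this vertex would join the non-local bubbles, and no vertex would leave them. So this is impossible. As $|A(\alpha)|\leq2k-2$ by Corollary~\ref{cor:gamma}(i), Lemma~\ref{lem:thin} applies to $K$.
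\end{proof}

The labels to which a bubble of $\PP$ attaches form a clique of $\Gamma$. So each bubble belongs to exactly one piece. For a piece $D$, let $H_D$ be the subgraph of $H$ induced by the paths $P_\alpha$ with $\alpha\in D$ and the bubbles belonging to $D$. For an inner vertex $v$ of such a path $P_\alpha$, let $d_D(v)$ be the number of its neighbours in $H_D-P_\alpha$.

Let $\kappa=\kappa(D)$ consist of the labels in $D$ with a neighbour in $\lambda\sm D$, together with $\omega$ if $\omega\in D$. For $\alpha\in\kappa$, let $Z_\alpha$ be the set of vertices of $P_\alpha$ that have a neighbour in $H-H_D$, lie in an adhesion set, or lie on the side. The \emph{surplus} of $\alpha$ in $D$ is
\[\sigma(D,\alpha)=\sum_v\bigl(d_D(v)-2\deg_D\alpha\bigr),\]
where $v$ ranges over the inner vertices of $P_\alpha$ with $v\in Z_\alpha$ and $d_D(v)>0$. This is a signed version of the notion of richness in~\cite{FKMPW}.

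If $\alpha\neq\omega$ lies in at least two pieces, then
\begin{equation}\label{eq:vertex}
\sum_{D\ni\alpha}\sigma(D,\alpha)\geq(2k-\mu(\alpha))(\ell-1)\geq0.
\end{equation}
Indeed, every inner vertex $v$ of $P_\alpha$ has $\sum_Dd_D(v)\geq2k-|A(\alpha)|=2\deg\alpha+2k-\mu(\alpha)$. It is counted either for no piece or for all pieces with $d_D(v)>0$. The latter holds for the $\ell-1$ inner vertices in adhesion sets.

\begin{lem}\label{lem:piece}
For each piece $D$ there are numbers $m_\beta$, $\beta\in D$, such that with $m=\max_{\alpha\in\kappa}m_\alpha$ the following hold.
\begin{enumerate}[(i)]
\item $\sigma(D,\alpha)\leq\sum_{\beta\in N_D(\alpha)}(m_\beta-m_\alpha)+O(1)$ for all $\alpha\in\kappa$.
\item $m_\beta\geq\ell$ and $(|\kappa|+1)m_\beta\leq|\kappa|m+O(1)$ for all $\beta\in D\sm\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Every linkage $\QQ$ of $H_D$ extends by the other paths of $\PP$ to a linkage of $H$. Its permutation fixes each $\alpha\in\kappa$. For $\alpha=\omega$ this is part of the definition of an open band. Otherwise it follows from (B2), because $\alpha$ is the only neighbour in $D$ of some label outside $D$. Applying this to initial segments of $\QQ$ shows that $Q_\alpha$ contains all $\alpha$-vertices.

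Any vertex of $Z_\alpha$ that is neither an $\alpha$-vertex nor on the side is joined, outside $H_D$, to a path $P_\gamma$ with $\gamma\notin D$ and $\alpha\gamma\in E(\Gamma)$. Since $\gamma$ has only one neighbour in $D$, we obtain:
\begin{equation}\label{eq:exposed}
\parbox{0.85\textwidth}{for every linkage $\QQ$ of $H_D$, each vertex of $Z_\alpha$ lies on $Q_\alpha$ or in a bubble of $\QQ$ in $H_D$ that attaches only to $Q_\alpha$.}
\end{equation}

Choose $\QQ$ so that the union $O$ of its bubbles that meet $\bigcup_{\alpha\in\kappa}Z_\alpha$ is as large as possible, and put $K=H_D-O$. By maximality, each vertex of $K$ that lies in some $Z_\alpha$ or has a neighbour in $O$ is on every linkage of $K$. Since $\Lambda(D)\neq\emptyset$, Corollary~\ref{cor:gamma}(ii) gives $2|D|+|A(D)|\leq2k+1$. So Lemma~\ref{lem:thin} applies to $K$.

For $\alpha\in\kappa$, let $Z'_\alpha$ be the set of vertices of $Q_\alpha$ with a neighbour in $K-Q_\alpha$. On $Q_\alpha$, \emph{keep} only the first vertex and the vertices of $Z'_\alpha$, and extend their lifetimes to the right to close the gaps. On the other paths keep all vertices. Let $m_\beta$ be the number of vertices kept on $Q_\beta$. By Lemma~\ref{lem:life}(iv), a path $Q_\alpha$ with $\alpha\in\kappa$ shares no finite endpoint of a lifetime with another path. Hence
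\begin{equation}\label{eq:edges}
\text{there are at most $m_\alpha+m_\beta$ edges between $Q_\alpha$ and $Q_\beta$.}
\end{equation}

We first prove (ii). Let $\beta\in D\sm\kappa$. Then $\omega\notin D$, because the piece containing $\omega$ is an edge with both ends in $\kappa$. So $|\Lambda(D)|\geq|\kappa|$. Clearly $m_\beta\geq\ell$.

For an inner vertex $v$ of $Q_\beta$, let $U$ be the set of vertices on paths with labels in $D\sm\kappa$ whose lifetimes lie in $I(v)$. Apart from $A(D)$ and at most $2|D|$ further vertices, the neighbours of $U$ are kept vertices on paths with labels in $\kappa$ whose lifetimes lie in $I(v)$. By~\eqref{eq:conn} and Corollary~\ref{cor:gamma}(ii), there are at least $|\kappa|$ of these. Their lifetimes have at least $|\kappa|+1$ endpoints, all in the interior of $I(v)$. Summing over $v$ gives $(|\kappa|+1)(m_\beta-2)\leq|\kappa|m$.

For (i), fix $\alpha\in\kappa$. Let $L$ be induced by $Q_\alpha$ and the bubbles that meet $Z_\alpha$. Form $J$ by adding to $L$ a vertex $z$ joined to $Z_\alpha$ and a vertex $z'$ joined to $Z'_\alpha$. Let $\Omega$ consist of the first vertex of $Q_\alpha$, then $z$, then the last vertex of $Q_\alpha$, and then $z'$. A cross would reroute $Q_\alpha$ in contradiction to~\eqref{eq:exposed}. We examine a hidden set $U$.

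\begin{itemize}
\item If $U$ misses $Z_\alpha\cup Z'_\alpha$, then it has at most $3+|A(\alpha)|$ neighbours in $G$. This contradicts~\eqref{eq:conn}.
\item If $U$ meets $Z'_\alpha$, then its neighbours are $z'$ and two vertices of $Q_\alpha$. So it misses $Z_\alpha$ and contains any bubble of $\QQ$ that it meets. Hence it meets none, and it is a subpath of $Q_\alpha$.
\item If $U$ meets $Z_\alpha$ but not $Z'_\alpha$, then its neighbours are $z$ and two vertices of $P_\alpha$. So it neither meets nor is adjacent to another path of $\PP$. By Lemma~\ref{lem:reference} it meets no bubble of $\PP$, and it is a subpath of $P_\alpha$.
\end{itemize}
Each hidden set is thus an induced path joined to $z$ or $z'$, and it can be put back into the drawing. So $J$ is planar.

The inner vertices $v$ of $P_\alpha$ with $d_D(v)=0$ lie in $Z_\alpha\sm Z'_\alpha$. Delete their edges to $z$ and suppress them. The graph stays simple, since $P_\alpha$ is induced. Writing $[\,\cdot\,]$ for the indicator, Euler's formula gives
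\begin{equation}\label{eq:euler}
\sum_v\bigl(\deg_L(v)-6+2[v\in Z_\alpha]+2[v\in Z'_\alpha]\bigr)\leq0,
\end{equation}
where $v$ ranges over the remaining vertices of $L$.

Let $g=\deg_D\alpha$, and let $c(v)$ be the number of neighbours of $v$ in $K-Q_\alpha$. Ignore the two ends of $Q_\alpha$, at a cost of $O(1)$. If $v\in Z_\alpha$, then $\deg_L(v)+c(v)=d_D(v)+2$. If $v\notin Z_\alpha$, then $\alpha\neq\omega$, and Corollary~\ref{cor:gamma}(i) gives
\[\deg_L(v)+c(v)\geq2k+2-|A(\alpha)|\geq2+2\deg\alpha\geq2g+4.\]
In each of the four cases, the term of $v$ in~\eqref{eq:euler} is therefore at least
\[[v\in Z_\alpha]\,(d_D(v)-2g)-[v\in Z'_\alpha]\,(c(v)-2g).\]
Hence $\sigma(D,\alpha)\leq\sum_{v\in Z'_\alpha}c(v)-2gm_\alpha+O(1)$. Edges from $Q_\alpha$ to $K-Q_\alpha$ end on paths $Q_\beta$ with $\beta\in N_D(\alpha)$, so (i) follows from~\eqref{eq:edges}.
\end{proof}

\begin{thm}\label{thm:band}
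There is no long closed band. In a long open band, let $d(v)$ be the number of neighbours of $v$ in $H-P_\omega$. Then $\sum_v(d(v)-2)\leq0$, where $v$ ranges over the inner vertices of the side.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:narrow} and the definition of an open band, $\Gamma[\lambda]$ is not a piece. For a block $\Delta$ of $\Gamma[\lambda]$, let $\sigma(\Delta,\alpha)$ be the sum of the surpluses of $\alpha$ in the pieces of $\Delta$. If $\Delta$ is $2$-connected and triangle-free, its pieces are its edges, and both ends of each edge lie in $\kappa$. Lemma~\ref{lem:piece}(i) then gives
\begin{equation}\label{eq:sum}
\sum_{\alpha\in\Delta}\sigma(\Delta,\alpha)\leq O(1).
\end{equation}

Suppose that $\Gamma[\lambda]$ is itself such a block, so that the band is closed. By~\eqref{eq:vertex} and~\eqref{eq:sum}, $\mu(\alpha)=2k$ for all $\alpha$. By Corollary~\ref{cor:gamma}(iii), $\Gamma[\lambda]$ is a cycle. So each label is adjacent to $2k-4$ apices, and by Corollary~\ref{cor:gamma}(ii) adjacent labels are adjacent to the same ones. This contradicts Lemma~\ref{lem:cycle}.

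So $\Gamma[\lambda]$ has a cut-vertex. Root its block tree at $\omega$ if the band is open, and at a cut-vertex if it is closed. We show by induction from the leaves that every block $\Delta$, with parent vertex $\alpha_0$, satisfies
\begin{equation}\label{eq:poor}
\sigma(\Delta,\alpha_0)\leq-\eps\ell.
\end{equation}
Call the other cut-vertices in $\Delta$ its \emph{children}. By induction and~\eqref{eq:vertex}, each child $\alpha$ has $\sigma(\Delta,\alpha)\geq\eps\ell$.

Suppose that $\Delta$ is a piece, and use Lemma~\ref{lem:piece}. By (ii), each $\beta\notin\kappa$ has $m_\beta\leq m-\eps\ell$. By (i), each child $\alpha$ then has $m_\alpha\leq m-\eps\ell$ as well, for a smaller $\eps$. Hence $m=m_{\alpha_0}$, and (i) gives~\eqref{eq:poor}.

Otherwise $\Delta$ is $2$-connected and triangle-free, and $\deg\alpha_0\geq3$. Every $\alpha\in\Delta$ other than $\alpha_0$ has $\sigma(\Delta,\alpha)\geq0$. A neighbour $\alpha$ of $\alpha_0$ in $\Delta$ even has $\sigma(\Delta,\alpha)\geq\ell-1$, by~\eqref{eq:vertex} and Corollary~\ref{cor:gamma}(iii). So~\eqref{eq:sum} gives~\eqref{eq:poor}.

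In a closed band, \eqref{eq:poor} contradicts~\eqref{eq:vertex} at the root. In an open band, \eqref{eq:poor} for the edge at $\omega$ gives the stated inequality, since the vertices with $d(v)=0$ only decrease the sum.
\end{proof}

\section{Constructing a Linkage}\label{sec:main}

We need three results from the theory of graph minors.

\begin{thm}[Robertson and Seymour~\cite{RS13}]\label{thm:clique}
Every $2k$-connected graph with a $K_{3k}$ minor is $k$-linked.
\end{thm}

\begin{thm}[Robertson and Seymour~\cite{RS22}]\label{thm:irrelevant}
There is an $h$ with the following property. Let a graph be the union of a plane graph $K$ and a graph $K'$. Let $v\in K$ be enclosed by $h$ disjoint cycles of $K$ whose closed discs avoid $K'$. Then any two disjoint paths with ends in $K'$ can be replaced by two disjoint paths with the same respective ends that avoid $v$.
\end{thm}

The third is the part of~\cite[Theorem~2]{DKMW} that we use, specialised to $K_{3k}$ and to $2k+2$ cycles around each vortex.

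\begin{thm}[Diestel, Kawarabayashi, M\"uller and Wollan]\label{thm:structure}
There is a $c=c(k)$, and for every $r$ there is a $w_0=w_0(k,r)$, such that the following holds. Let $G$ have tree-width at least $w_0$ and no $K_{3k}$ minor. Then for some set $A^*$ of at most $c$ vertices, $G-A^*$ is the edge-disjoint union of a graph $G_0$ drawn in a surface of Euler genus at most $c$, at most $c$ disjoint \emph{large vortices}, and some \emph{small vortices}. These have the following properties.
\begin{enumerate}[(a)]
\item Vortices meet each other only in $G_0$. The vertices of a vortex in $G_0$, its \emph{society vertices}, lie on the boundary of a disc whose interior avoids $G_0$ and the other such discs. A small vortex has at most three society vertices, and any two are joined in it by a path that avoids the third. Let $G_0'$ arise from $G_0$ by drawing all missing edges between them in its disc.
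\item Let a large vortex have society vertices $w_1,\ldots,w_m$, in order. It has a path-decomposition $X_1,\ldots,X_m$ in which the society vertices in $X_i$ are exactly $w_{i-1}$ and $w_i$, where $w_0$ is read as $w_1$. The sets $Z_i=(X_i\cap X_{i+1})\sm\{w_i\}$ have a common size, at most $c$. For $1<i<m$ there are $|Z_i|$ disjoint $Z_{i-1}$--$Z_i$ paths in $X_i$ that avoid the society. A further path $P$, disjoint from these, lies in this vortex and the small vortices and meets $G_0$ exactly in $w_1,\ldots,w_m$, in this order.
\item The society of each large vortex is enclosed by disjoint cycles $C_1,\ldots,C_{2k+2}$ of $G_0'$ that bound nested discs, with $C_1$ outermost. Each vertex of $C_i$ is joined to the society by a curve that meets $G_0'$ only in vertices, and in at most $2k+4-i$ of them. The closed discs bounded by the cycles $C_1$ of different vortices are disjoint.
\item $G_0'$ contains an $r$-wall that is drawn flat in a closed disc disjoint from all those discs.
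\end{enumerate}
\end{thm}

\begin{thmmain}
For every $k$ there is an $N$ such that every $(2k+2)$-connected graph with at least $N$ vertices is $k$-linked.
\end{thmmain}

\begin{proof}
Choose $r$ large in terms of $k$, and let the tree-width threshold $w_0$ be given by Theorem~\ref{thm:structure}. Suppose that $|G|$ is large in terms of $k$ and this threshold.

\begin{clm}
The tree-width of $G$ is at least the threshold.
\end{clm}

\begin{proof}
If not, take a tree-decomposition of smaller width in which no bag contains another. Deleting a bag leaves at least as many components as the degree of its node. By Lemma~\ref{lem:many}, these degrees are bounded. So the tree has a long path. This gives a long sequence of separations $(U_i,V_i)$ of bounded order, with $U_i$ strictly increasing and $V_i$ decreasing.

Let $q$ be the largest order in the sequence. Call $i$ \emph{deficient} if some separation of order less than $q$ lies weakly between the $i$th and the next. If many indices are deficient, pass to these smaller separations, for every second such index, and repeat. Eventually we find a long stretch without deficient indices. By Menger's theorem, the graphs $G[V_{i-1}\cap U_i]$ in this stretch form a strip. Lemma~\ref{lem:factor} yields a long regular strip.

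If all its foundational paths are trivial, then every bag contains a component of $G-\theta$, contrary to Lemma~\ref{lem:many}. Otherwise, after dropping the first bag, we obtain a long closed band. This contradicts Theorem~\ref{thm:band}.
\end{proof}

By Theorem~\ref{thm:clique} we can now apply Theorem~\ref{thm:structure}. From here on, \emph{bounded} means bounded in terms of $k$, independently of $r$.

If a small vortex consists only of society vertices, regard its edges as part of $G_0$ and discard it. Each remaining small vortex contains a connected set with at most three neighbours outside $A^*$, and thus at least $2k-1$ neighbours in $A^*$. By Lemma~\ref{lem:many}, boundedly many small vortices remain. Passing to a subwall, we may assume that the disc of the wall contains none of their society vertices. Finally, we regard any edge of a path $P$ from (b) that now lies in $G_0$ as an edge of its large vortex instead.

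If $|Y|$ is small compared with $r$, exactly one component of $G-Y$ contains a row of the wall. We call it the \emph{big} component. The \emph{rank} of a vertex set $Z$ is the least size of a set $Y$ such that $Z$ misses the big component of $G-Y$. Truncated at a value that grows with $r$, this is the rank function of a matroid, the matroid of the tangle of the wall~\cite[Section~12]{RS10}.

\begin{clm}\label{clm:low}
Let $Z$ be the set of vertices of $G_0$ that lie in no society and have degree at most five in $G_0$. Then $Z$ has bounded rank.
\end{clm}

\begin{proof}
Each vertex of $Z$ has at least $2k-3$ neighbours in $A^*$. If the rank is large, there is therefore a large independent set $Z'\subseteq Z\sm T$ of the matroid whose vertices are all adjacent to the same $(2k-3)$-set $A'\subseteq A^*$.

Delete $\min\{2,|A'\sm T|\}$ vertices of $A'\sm T$, and take $2k$ disjoint paths from $T$ to $A'\cup Z'$. If $j$ of them end in $Z'$, then $j-3$ vertices of $A'$ are unused. The edges between $A'$ and $Z'$ complete the linkage unless more than $j-3$ pairs have both ends in $Z'$. This leaves two cases. Either $j=3$, $A'\subseteq T$ and $T\sm A'$ contains a pair, or $j=4$, $|A'\sm T|=1$ and $T\sm A'$ consists of two pairs. In both cases $A'=A_0\cup\{a\}$, where $A_0$ consists of $k-2$ pairs.

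By connectivity, $T$ is independent in the matroid. After discarding at most $2k$ vertices of $Z'$, we may assume that $T\cup Z'$ is independent. Choose $Z_0\subseteq Z'$ with $|Z_0|=k-2$. The pairs in $A_0$ can be joined through $Z_0$. So the other two pairs cannot be linked in $J=G-A_0-Z_0$. Apply Theorem~\ref{thm:cross} to $J$, with these four terminals in alternating order.

Let $U$ be a hidden set, and put $Y=A_0\cup Z_0\cup N_J(U)$. Then $|Y|\leq3k-3<|T\cup Z_0|$. So $T\cup Z_0$ meets the big component of $G-Y$, and hence $U$ does not. It follows that $U\cup Y$ contains at most $3k-3$ vertices of $Z'$, and in particular $a\notin U$.

Since $G-A_0$ is $6$-connected, each hidden set has a neighbour in $Z_0$. The vertices of $Z_0$ have bounded degree, so there are boundedly many hidden sets. In the planar graph given by Theorem~\ref{thm:cross}, all but boundedly many vertices therefore have degree at least six, while $a$ has degree at least $|Z'|-O(1)$. This contradicts Euler's formula.
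\end{proof}

Let $X$ be a bounded set that contains $T$, $A^*$ and the society vertices of the small vortices, and such that $Z$ misses the big component of $G-X$. We now cut the surroundings of each large vortex into strips.

By (c), each vertex of $C_i$ shares a face with a vertex of $C_{i+1}$, or with a society vertex if $i=2k+2$. In each face concerned, fix one such inner vertex. Join every vertex of $C_i$ to the fixed vertex of one of its faces, by curves that do not cross and that avoid the interior of the vortex disc. Concatenating these gives a curve from each vertex of $C_1$ to the society. It meets every $C_i$ once, and two such curves coincide from their first common point on.

To a curve that ends in $w_i$ we assign the \emph{adhesion set} formed by its vertices, $Z_i$ and $A^*$. Here $Z_m$ is read as $Z_{m-1}$, or as $\emptyset$ if $m=1$. Two consecutive curves, ending in $w_i$ and $w_j$, define a \emph{sector}. It consists of the part of $G_0$ between them, the parts $X_{i+1},\ldots,X_j$ of the vortex, the two adhesion sets, and the edges from all these to $A^*$. One sector wraps around from $w_m$ to $w_1$. Add its adhesion sets and $w_m$ to $X$.

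Set aside this sector, and every sector that contains a vertex of $X$ not lying in both of its adhesion sets. Every vertex lies in a cyclic interval of sectors, so boundedly many are set aside. In each remaining interval of sectors, a vertex of $X$ is either absent or lies in all adhesion sets. Such an interval is a strip of bounded adhesion. Its foundational linkage consists of segments of the cycles $C_i$, of $P$ and of the other paths in (b), together with the vertices of $A^*$.

By Lemma~\ref{lem:factor}, these strips split into boundedly many single sectors and long regular strips. In each regular strip, consider the band $(H,A)$ that contains the segment $P_\omega$ of $C_1$. Call it \emph{deep} if $H$ contains a society vertex. Otherwise $H\subseteq G_0$.

\begin{clm}\label{clm:open}
Every deep band is open, with side $P_\omega$.
\end{clm}

\begin{proof}
A path in $H$ from $C_1$ to the society meets all $2k+2$ cycles. So their segments are non-trivial and lie in $H$, and the band is wide. All edges at interior vertices off $C_1$ lie in the strip.

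Take any linkage of the strip, and let $R_1$ and $R_2$ be its paths that start on $C_1$ and $C_2$. Let the first curve of the strip end in $w_j$. Suppose that $R_1$ or $R_2$ meets the society, and let $w_i$ be the first vertex where it does so. Its initial segment up to $w_i$, together with $Z_i$, separates $Z_j\cup\{w_j\}$ from the last adhesion set. So $|Z_i|+1$ other paths must meet $Z_i$, which is impossible.

Hence $R_1$ and $R_2$ are drawn in the surface, and $R_2$ separates $R_1$ from all other paths of the band. So $\omega$ has degree one in $\Gamma[\lambda]$. Every vertex of $P_\omega$ belongs to the adhesion set of a sector, so it lies on some path of the linkage. By planarity that path is $R_1$.
\end{proof}

Add to $X$ the first and last adhesion sets of all the regular strips and of all the other sectors. It is still bounded. Let $M$ be the vertex set of the big component of $G-X$, with the vertices of deep bands removed, except for those on their sides.

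The big component can enter the disc bounded by $C_1$ only through the bands $(H,A)$ just defined. So every vertex of $M$ lies in $G_0$ and in no society. By the choice of $X$, its degree in $G_0$ is at least six.

\begin{clm}\label{clm:six}
All but boundedly many vertices of $M$ have degree exactly six in $G_0$.
\end{clm}

\begin{proof}
Take the edges of $G_0$ that have an end in $M$, except those that join the side of a deep band to the rest of that band. Their ends lie in $M\cup X$. For each deep band whose side meets $M$, draw a new vertex in the region of the band and join it to all inner vertices of the side. The result is a simple graph $F$ with at most $|M|+O(1)$ vertices, drawn in the surface.

Each new edge contributes two to the degree sum of $F$. By Claim~\ref{clm:open} and Theorem~\ref{thm:band}, this makes up for the degrees that the side vertices have lost. Euler's formula now gives
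\[\sum_{v\in M}\deg_{G_0}(v)\leq2|E(F)|\leq6|M|+O(1).\]
Every term on the left is at least six, so the claim follows.
\end{proof}

As $r$ is large, we can pass to a large subwall whose disc contains no vertex of $X$ and no exception to Claim~\ref{clm:six}. For a subwall $W$ of it, take the part of $G_0$ drawn in the closed disc of $W$, and let $K(W)$ be the component that contains $W$. Every vertex of $K(W)$ lies in $M$ and has degree six in $G_0$. So it has at least $2k-4$ neighbours in $A^*$.

Choose $2k+2$ rows and, between the first two of them, a long sequence of disjoint large subwalls $W$ side by side. Suppose that each $K(W)$ has at least $2k-3$ neighbours in $A^*$. Then many of them are adjacent to a common $(2k-3)$-set $A'$. We form a strip whose foundational paths are the chosen rows and the vertices of $A'$. Each bag contains wall paths between consecutive chosen rows, and one of these graphs $K(W)$, joined to the second row and to $A'$. Lemma~\ref{lem:factor} gives a long wide band in which the label $\alpha$ of the second row has $\mu(\alpha)\geq4+(2k-3)$. This contradicts Corollary~\ref{cor:gamma}(i).

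So some $K(W)$ has exactly $2k-4$ neighbours in $A^*$. Call their set $A_0$. Every vertex of $K(W)$ is adjacent to all of $A_0$. The rows of $W$, together with $A_0$, thus give a long wide band as in Lemma~\ref{lem:universal}. Hence $A_0$ consists of $k-2$ pairs, and $T\sm A_0$ consists of two pairs.

The graph $G-A_0$ is $6$-connected, so it contains disjoint paths for these two pairs~\cite{J}. It is the union of the plane graph $K(W)$ and a graph that contains the four terminals and meets $K(W)$ only on the boundary of $W$. Choose $k-2$ vertices in the interior of $W$, each enclosed by its own $h$ cycles of $W$, with the discs of different vertices disjoint. Applying Theorem~\ref{thm:irrelevant} to these vertices in turn, and deleting each after it is treated, we can make the two paths avoid them all. Now join the $k-2$ pairs in $A_0$ through these vertices. This gives the desired paths, a final contradiction.
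\end{proof}

\section{Discussion}

The graphs that show Theorem~\ref{thm:main} to be sharp arise from large $5$-connected planar graphs with a non-triangular face by adding $2k-4$ vertices adjacent to all their vertices~\cite{FKMPW}. The same configuration, with degree six in place of five, is what remains at the end of our proof.

Section~8 of~\cite{FKMPW} identifies two obstacles to lowering the connectivity from $2k+3$ to $2k+2$. The first is that the degree count there needs a small excess at every vertex. We obtain the strict inequality~\eqref{eq:poor} from the leaves of the block tree instead, and treat the remaining equality case in Lemma~\ref{lem:cycle}. The second is that a block may be too large to be compressed and yet too small to win the token game. With Corollary~\ref{cor:gamma}(ii), this can happen only when the block is all of $\Gamma[\lambda]$, and Lemmas~\ref{lem:bubble}, \ref{lem:span} and~\ref{lem:narrow} exclude that case.

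The number $N$ depends on the constants in the structure theorem and is enormous. Our proof says nothing about small graphs. In particular, it does not decide whether J{\o}rgensen's example is extremal, that is, whether every $(3k-2)$-connected graph is $k$-linked for large $k$.

\end{document}
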